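\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ls}{(\!(\eps)\!)}
\newcommand{\ps}{[\![\eps]\!]}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
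\DeclareMathOperator{\length}{length}

\title[Beyond unimodality]{Beyond unimodality: the Charney--Davis inequality for lattice polytopes and Frobenius split algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reiner and Welker asked whether Gorenstein Koszul algebras satisfy the Charney--Davis inequality. In general they do not. We prove that they do if they are Frobenius split in characteristic two and have a quadratic Gr\"obner basis, or are linear sections of an algebra that has one. In particular, the inequality holds for the $h^*$-polynomial of every Gorenstein lattice polytope with a quadratic triangulation. The proof replaces the Lefschetz element by a linear form with noncommutative coefficients which squares to zero and is exact outside the middle degree.
\end{abstract}

\maketitle

\section{Lattice polytopes and quadratic algebras}

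Let $P$ be a $d$-dimensional polytope with vertices in $\Z^d$, and write
\[\sum_{n\ge0}\#(nP\cap\Z^d)\,t^n\ =\ \frac{h^*_P(t)}{(1-t)^{d+1}}.\]
This is the Hilbert series of the semigroup algebra $\kk[P]$ of the cone over $P$. The algebra is Cohen--Macaulay, and it is Gorenstein exactly when $h^*_P$ is palindromic. In that case $P$ is called \textbf{Gorenstein}. The \textbf{reflexive} polytopes are the Gorenstein polytopes for which $h^*_P$ has degree $d$.

Adiprasito, Papadakis, Petrotou and Steinmeyer \cite{APPS} proved the conjecture of Hibi and Ohsugi: if $P$ is Gorenstein and $\kk[P]$ is generated in degree one, then $h^*_P$ is unimodal. One would like to know what lies beyond this. Log-concavity fails \cite{Fer2}. The other classical refinement of unimodality comes from writing a palindromic polynomial $h$ of degree $s$ as
\[h(t)\ =\ \sum_{c\le s/2}\gamma_c\,t^c(1+t)^{s-2c},\qquad \gamma(u):=\sum_c\gamma_cu^c,\]
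and asking for the signs of the $\gamma_c$. For even $s$ the last coefficient is $(-1)^{s/2}h(-1)$, and its nonnegativity is the \textbf{Charney--Davis inequality}.

The inequality needs a hypothesis on the relations of the algebra. It fails for the reflexive triangle with $h^*=1+t+t^2$, whose algebra is a cubic hypersurface; see \cite{Fer1} for subtler examples with negative $\gamma_c$. Charney and Davis \cite{CD} conjectured it for face rings of flag spheres, as a case of Hopf's conjecture on Euler characteristics. Reiner and Welker \cite{RW} put the problem in its algebraic setting.

\begin{quest}[Reiner--Welker]\label{q:RW}
Does the $h$-polynomial of a Gorenstein Koszul algebra satisfy the Charney--Davis inequality?
\end{quest}

D'Al\`i and Venturello \cite{DV} showed that the answer is no, even for algebras with a quadratic Gr\"obner basis. Their examples are not reduced. We show that the answer becomes yes under a condition on the singularities.

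Call a standard graded algebra \textbf{LG-quadratic} if it is the quotient, by a regular sequence of linear forms, of an algebra whose defining ideal has a quadratic Gr\"obner basis. Such algebras are Koszul, and this is the usual way of proving that an algebra is Koszul \cite{Con}. An algebra $R$ of characteristic two is \textbf{Frobenius split} if $R^2\subseteq R$ is a direct summand of $R$ as an $R^2$-module, and $R$ is reduced. Here $R^2$ is the subring of squares.

\begin{thm}\label{thm:alg}
Let $R$ be a standard graded Gorenstein algebra over a perfect field $\kk$ of characteristic two. Assume that $R$ is LG-quadratic and Frobenius split. If its $h$-polynomial has even degree $s$, then
\[(-1)^{s/2}\,h_R(-1)\ \ge\ 0.\]
\end{thm}

A \textbf{quadratic triangulation} of $P$ is one that is regular, unimodular and flag. Alcoved polytopes, and among them order polytopes, have such triangulations; see \cite{HPPS} for many more examples. If $P$ has one, then $\kk[P]$ is standard graded and has a quadratic Gr\"obner basis \cite[Chapter 8]{Stu}. The algebra $\mathbb F_2[P]$ is always Frobenius split: keep the monomials that are squares, and send the others to zero. This gives the first part of the following theorem.

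\begin{thm}\label{thm:poly}
Let $P$ be a Gorenstein polytope with a quadratic triangulation, and let $s$ be the degree of $h^*_P$.
\begin{enumerate}
\item If $s$ is even, then $(-1)^{s/2}h^*_P(-1)\ge0$.
\item If $P$ is reflexive, then all coefficients of $\gamma\big(\frac{1+x}{4}\big)$ are nonnegative, that is,
\[\sum_{c\ge j}\binom cj4^{-c}\gamma_c\ \ge\ 0\qquad\text{for all }j.\]
In particular $\gamma_{\lfloor d/2\rfloor}\ge0$ for both parities of $d$, and $h^*_P$ has no root on the unit circle other than $-1$.
\end{enumerate}
\end{thm}

We do not prove that every $\gamma_c$ is nonnegative, except in low degree (Corollary~\ref{cor:low}).

Theorem~\ref{thm:poly} is not a statement about flag spheres in disguise. A triangulation of $P$ is a ball, and its face ring is usually not Gorenstein. Bruns and R\"omer \cite{BR} do produce a sphere with $h$-polynomial $h^*_P$, but their construction changes the triangulation and is not known to preserve flagness. We therefore work on both fibers of the Gr\"obner degeneration. The special fiber has the combinatorial structure that we need, and the general fiber has the duality.

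Cases of the inequality in the literature include flag $3$-spheres, by Davis and Okun \cite{DO}; barycentric subdivisions, by Karu \cite{Kar}; and order polytopes of graded posets, by Reiner and Welker \cite{RW} and Br\"and\'en \cite{Bra}.

Our proof draws on two sources. Davis and Okun read the inequality as a vanishing theorem for the $\ell^2$-homology of a right-angled Coxeter group. Avramidi, Okun and Schreve \cite{AOS2,AOS3} study the mod $p$ version of this homology, with coefficients in a skew field. The second source is the principle that, in characteristic two, one detects a class by squaring it. It is due to Papadakis and Petrotou \cite{PP} and drives \cite{APPS}; its relation to the Frobenius map is developed in \cite{AKOPP}. We square with noncommutative coefficients, in the manner of Steenrod \cite{Ste}.

In Section~\ref{sec:exact} we state the algebraic theorem behind these results and derive its numerical consequences. Section~\ref{sec:square} reduces that theorem to a vanishing statement for tensor squares. We prove the statement for monomial algebras in Section~\ref{sec:monomial}, and carry it along a Gr\"obner degeneration in Section~\ref{sec:deform}. Section~\ref{sec:open} lists open questions.

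\section{Exact differentials and their consequences}\label{sec:exact}

From now on all fields have characteristic two. Let $B$ be a commutative standard graded algebra over a field. A \textbf{$B$-differential} on a vector space $M$ is an element
\[X=\sum_v x_v\otimes y_v\ \in\ B_1\otimes\End(M)\qquad\text{with}\qquad X^2=0\ \text{ in }B_2\otimes\End(M).\]
For every graded $B$-module $F$, multiplication by $X$ makes the spaces $F_i\otimes M$ into a cochain complex. We write $H^i(F;M)$ for its cohomology. A $B$-differential induces a differential over every graded quotient of $B$.

\begin{thm}\label{thm:exact}
Let $R$ be a Gorenstein, LG-quadratic and Frobenius split algebra over a perfect field $\kk$, and let $K=\kk\ls$. Let $A$ be an Artinian reduction of $R\otimes K$ by linear forms, and let $s$ be its socle degree. There are a nonzero $K$-vector space $\bM$, an $A$-differential on $\bM$, and a ring $\bQ$ of endomorphisms of $\bM$ commuting with it, such that $\bM$ has finite length over $\bQ$ and
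\[H^i(A;\bM)=0\qquad\text{for all }i\ne s/2.\]
\end{thm}

The dimensions of the $A_i$ are the coefficients of $h_R$. Taking Euler characteristics gives, for even $s$,
\[h_R(-1)\cdot\length_{\bQ}\bM\ =\ (-1)^{s/2}\length_{\bQ}H^{s/2}(A;\bM).\]
So Theorem~\ref{thm:exact} implies Theorem~\ref{thm:alg}.

The splitting hypothesis is often automatic. An algebra with a squarefree initial ideal is $F$-injective \cite{KV}, and a Gorenstein $F$-injective algebra is Frobenius split \cite{Fed}. Hence we have the following.

\begin{cor}
Over a perfect field of characteristic two, the Charney--Davis inequality holds for every Gorenstein algebra with a squarefree quadratic initial ideal. In particular it holds for every homogeneous Gorenstein algebra with straightening law.
\end{cor}

When the algebra is its own degeneration, this is the inequality for flag homology spheres over $\mathbb F_2$.

The second part of Theorem~\ref{thm:poly} follows from the first by taking products with cross-polytopes. We use the orthogonality of their Ehrhart polynomials, for which compare \cite{BCKV}.

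\begin{proof}[Proof of Theorem~\ref{thm:poly}(2)]
Let $E_P$ be the Ehrhart polynomial of $P$. Let $E_m$ be that of the cross-polytope $\Diamond_m$, so that $\sum_nE_m(n)t^n=(1+t)^m/(1-t)^{m+1}$. For a polynomial $E$, let $\lambda(E)$ be the value at $t=-1$ of the rational function $\sum_nE(n)t^n$. From $\sum_mE_m(n)x^m=(1+x)^n/(1-x)^{n+1}$ we get
\[\sum_{l,m}x^ly^m\sum_nE_l(n)E_m(n)t^n\ =\ \frac1{(1-x)(1-y)-t(1+x)(1+y)}.\]
At $t=-1$ the right side is $1/(2+2xy)$. Hence $\lambda(E_lE_m)=\frac12(-1)^m\delta_{lm}$.

Put $b_j=\sum_c\binom cj4^{-c}\gamma_c$. Substituting $4t=(1+t)^2-(1-t)^2$ in the $\gamma$-expansion gives
\[h^*_P(t)=\sum_j(-1)^jb_j(1-t)^{2j}(1+t)^{d-2j},\qquad\text{that is,}\qquad E_P=\sum_j(-1)^jb_jE_{d-2j}.\]
The product $P\times\Diamond_{d-2j}$ is reflexive of dimension $2(d-j)$. It has a quadratic triangulation because both factors do \cite{HPPS}. Part (1), applied to this product, says that
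\[0\ \le\ (-1)^{d-j}\lambda(E_PE_{d-2j})\ =\ b_j/2.\]
Finally, $h^*_P(t)=(1+t)^d\gamma(u)$ with $u=t/(1+t)^2$. If $|t|=1$ and $t\neq-1$, then $u\ge\frac14$, and so $\gamma(u)\ge b_0=2^{-d}h^*_P(1)>0$.
\end{proof}

In low degree we get everything, by the argument that Gal \cite{Gal} used for spheres.

\begin{cor}\label{cor:low}
Let $P$ be a Gorenstein polytope with a quadratic triangulation. If $h^*_P$ has degree at most four, or if $P$ is reflexive of dimension five, then all $\gamma_c$ are nonnegative and $h^*_P$ has only real roots.
\end{cor}

\begin{proof}
Assume $s\ge1$. The Artinian reduction $A$ is a quotient of a complete intersection of $h^*_1$ quadrics, so $\gamma_1=h^*_1-s\ge0$. By Theorem~\ref{thm:poly} also $\gamma_2\ge0$.

Since $A$ is Koszul, the series $1/h^*_P(-t)$ has nonnegative coefficients. By Pringsheim's theorem, $h^*_P$ has a root $-\rho$ of minimal modulus with $0<\rho\le1$. If $\rho=1$, then all roots lie on the unit circle, and $h^*_1\ge s$ forces $h^*_P=(1+t)^s$. Otherwise $\gamma$ has a negative root. As $\gamma$ has degree at most two and nonnegative coefficients, all of its roots are then negative, and so are all roots of $h^*_P$.
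\end{proof}

We close this section with some formal properties of differentials. Write $B^*$ for the graded dual of $B$, a module concentrated in degrees $\le0$. A $B$-differential on $M$ gives $B$-differentials
\begin{equation}\label{eq:ops}
\sum_vx_v\otimes y_v^{\,t},\qquad \sum_vx_v\otimes(y_v\otimes1+1\otimes y_v),\qquad\sum_vx_v\otimes[y_v,-]
\end{equation}
on $M^*$, on $M\otimes M$ and on $\End(M)$ respectively. They square to zero because $B$ is commutative and $2=0$.

\begin{lem}\label{lem:section}
Let $C$ be the quotient of $B$ by a regular sequence of linear forms, let $N$ carry a $B$-differential, and fix $i$. If $H^i(B;N)=0$, then $H^i(C;N)=0$. If $H^i(B^*;N)=0$, then $H^i(C^*;N)=0$.
\end{lem}

\begin{proof}
We may assume that $C=B/\ell$. The sequence $0\to B(-1)\to B\to C\to0$ and its dual give exact sequences
\[H^i(B;N)\to H^i(C;N)\to H^i(B;N),\qquad H^i(B^*;N)\to H^i(C^*;N)\to H^i(B^*;N).\qedhere\]
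\end{proof}

\section{Squaring}\label{sec:square}

The differential of Theorem~\ref{thm:exact} will be a Laurent series. Let $M$ be a $\kk$-vector space, put $R_K=R\otimes K$, and suppose that
\[X\in(R_K)_1\otimes_K\End_\kk(M)\ls\qquad\text{satisfies}\qquad X^2=0.\]
Applying \eqref{eq:ops} to the coefficients of the series, we obtain $R_K$-differentials on the four spaces
\[\bM=M\ls,\quad\bM'=M^*\ls,\quad\bE=(M\otimes_\kk M)\ls,\quad\bE'=(M^*\otimes_\kk M^*)\ls.\]
There are $K$-bilinear products $\bM\times\bM\to\bE$ and $\bM'\times\bM'\to\bE'$. There are also evaluation pairings $\bM\times\bM'\to K$ and $\bE\times\bE'\to K$, for which the differentials are adjoint. We extend the pairings by multiplication in $R_K$ or in $A$.

\begin{prop}\label{prop:square}
Let $R$ be Gorenstein and Frobenius split. Suppose that
\[H^q(A;\bE)=H^q(A;\bE')=0\qquad\text{for all }q<s.\]
If $i\ne s/2$, then $\langle u,u'\rangle=0$ in $A_s$ for all cocycles $u\in A_i\otimes\bM$ and $u'\in A_{s-i}\otimes\bM'$.
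\end{prop}

Write $A=R_K/(\theta_1,\dots,\theta_n)$. The splitting is used only through the implication
\begin{equation}\label{eq:closed}
\eta^2\in(\theta_1^2,\dots,\theta_n^2)\quad\Longrightarrow\quad\eta\in(\theta_1,\dots,\theta_n)\qquad\text{for }\eta\in R_K.
\end{equation}
To see this, note that $R_K$ is again Frobenius split, because $\kk$ is perfect. Now apply a splitting to an expression $\eta^2=\sum a_j\theta_j^2$, and take square roots.

To recognize elements of the ideal on the left of \eqref{eq:closed}, we use the Koszul complex with every parameter taken twice. Let
\[\cL=R_K\otimes\Lambda(e_1,\dots,e_n,e_1',\dots,e_n'),\qquad de_j=de'_j=\theta_j.\]
This is a commutative algebra with a derivation $d$. Let $\tau$ be the automorphism that exchanges $e_j$ and $e_j'$ for all $j$. The next lemma is a form of the Borsuk--Ulam theorem, and its proof is Ky Fan's parity count \cite{Fan}.

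\begin{lem}\label{lem:fan}
Let $a\in R_K$. Suppose that there are elements $c_r\in\cL$ of exterior degree $r$, for $r\ge1$, with
\[a=dc_1\qquad\text{and}\qquad(1+\tau)c_r=dc_{r+1}\quad\text{for all }r\ge1.\]
Then $a\in(\theta_1^2,\dots,\theta_n^2)$.
\end{lem}

\begin{proof}
Define an $R_K$-linear map $\varphi:\cL\to R_K/(\theta_1^2,\dots,\theta_n^2)$ by $\varphi(1)=1$ and
\[\varphi(e_{j_1}e'_{j_2}e_{j_3}e'_{j_4}\cdots)=\theta_{j_1}\theta_{j_2}\theta_{j_3}\theta_{j_4}\cdots\qquad\text{for }j_1<j_2<j_3<\cdots.\]
On all other exterior monomials let $\varphi$ be zero. We claim that $\varphi(dm)=\varphi((1+\tau)m)$ for every exterior monomial $m$ of positive degree.

If $m$ is divisible by some $e_je_j'$, then both sides vanish. Indeed, a term of $dm$ either still contains this product, or picks up the factor $\theta_j^2$ under $\varphi$.

Otherwise, order the factors of $m$ by their indices, and read $m$ as a word in the two letters ``unprimed'' and ``primed''. Let $\theta_m$ be the product of the corresponding parameters. The right side is $\theta_m$ if the word alternates, and zero if it does not. The left side is $\theta_m$ times the number of letters whose deletion leaves an alternating word that does not start with a primed letter. For an alternating word this number is one. For any other word it is zero or two: if some deletion works, then the word has exactly one pair of equal neighbors, and the deletions that work are those of these two letters. This proves the claim.

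It follows that $\varphi(a)=\varphi(dc_1)=\varphi(dc_2)=\cdots$, and this is zero because $c_r=0$ for $r>2n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
The argument is symmetric in $\bM$ and $\bM'$, so assume that $2i<s$.

Let $\cK=R_K\otimes\Lambda(e_1,\dots,e_n)$ be the Koszul complex, so that $\cL=\cK\otimes_{R_K}\cK$. Grade $\cK$ and $\cL$ by the degree in $R_K$ alone. Then $d$ has degree one. If $N$ carries a differential $X_N$, then $\cK\otimes N$ and $\cL\otimes N$ are complexes for $\delta=d+X_N$.

The surjection $\cK\otimes N\to A\otimes N$ is a quasi-isomorphism. To see this, filter by the sum of the degree and the exterior degree. The filtration is finite in each degree, the associated graded differential is $d$, and the $\theta_j$ form a regular sequence. Hence $u$ and $u'$ lift to cocycles
\[w\in\cK^i\otimes\bM,\qquad w'\in\cK^{s-i}\otimes\bM'.\]
Put $\zeta=\langle w,w'\rangle\in\cK^s$, and let $\eta\in(R_K)_s$ be its component of exterior degree zero. The image of $\eta$ in $A_s$ is $\langle u,u'\rangle$.

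We have $\cL=\cK\otimes\Lambda(e_1+e_1',\dots,e_n+e_n')$ and $d(e_j+e'_j)=0$. So $\cL\otimes\bE$ is a direct sum of copies of $\cK\otimes\bE$. By hypothesis, it has no cohomology in degrees below $s$.

Let $\tau$ act on $\cL\otimes\bE$ and on $\cL\otimes\bE'$ by also exchanging the two tensor factors of the coefficients. It commutes with $\delta$, and $(1+\tau)^2=0$. The element $w\otimes w\in\cL\otimes\bE$ is a $\tau$-invariant cocycle of degree $2i<s$. So $w\otimes w=\delta b_1$ for some $b_1$. Then $(1+\tau)b_1$ is a cocycle of smaller degree, and hence is again a coboundary. Continuing, we find elements $b_r$ of degree $2i-r$ with
\[w\otimes w=\delta b_1,\qquad(1+\tau)b_r=\delta b_{r+1}\quad\text{for all }r\ge1,\]
where $b_r=0$ for $r>2i$.

Now pair with the $\tau$-invariant cocycle $w'\otimes w'\in\cL\otimes\bE'$. The pairing takes values in $\cL$, commutes with $\tau$, and satisfies $d\langle b,b'\rangle=\langle\delta b,b'\rangle+\langle b,\delta b'\rangle$. The elements $\tilde c_r=\langle b_r,w'\otimes w'\rangle$ therefore satisfy
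\[\zeta\otimes\zeta=d\tilde c_1,\qquad(1+\tau)\tilde c_r=d\tilde c_{r+1}.\]
Let $c_r$ be the component of $\tilde c_r$ of exterior degree $r$. Then $\eta^2=dc_1$ and $(1+\tau)c_r=dc_{r+1}$. Lemma~\ref{lem:fan} gives $\eta^2\in(\theta_1^2,\dots,\theta_n^2)$. By \eqref{eq:closed}, $\eta$ vanishes in $A$.
\end{proof}

It remains to find coefficients that have finite length and whose tensor squares satisfy this vanishing hypothesis.

\section{Monomial algebras}\label{sec:monomial}

The following proposition makes no Gorenstein or Cohen--Macaulay assumption.

\begin{prop}\label{prop:monomial}
Let $T_0$ be the quotient of a polynomial ring over $\kk$ by an ideal generated by quadratic monomials. There is a nonzero $\kk$-vector space $M$ with a $T_0$-differential $X_0$ such that
\begin{enumerate}
\item $M$ has finite length over the ring $Q_0$ of endomorphisms commuting with $X_0$;
\item $H^i(T_0;\End_\kk M)=0$ for $i>0$;
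\item $H^i(T_0^*;M\otimes M)=H^i(T_0^*;M^*\otimes M^*)=0$ for $i<0$.
\end{enumerate}
\end{prop}

By polarization, $T_0$ is the quotient of the face ring $\kk[\Delta]$ of a flag complex by a regular sequence of linear forms. Properties (2) and (3) pass to this quotient by Lemma~\ref{lem:section}. So does (1), since the ring of commuting endomorphisms can only grow. We may therefore assume that $T_0=\kk[\Delta]$.

Let $V$ be the vertex set of $\Delta$. The quadratic dual of $\kk[\Delta]$ is
\[U=\kk\langle y_v:v\in V\rangle\big/\big(y_v^2\text{ for }v\in V,\ \ y_vy_w+y_wy_v\text{ for }\{v,w\}\in\Delta\big).\]
A $\kk[\Delta]$-differential is the same thing as a left $U$-module. Putting $g_v=1+y_v$ identifies $U$ with the group algebra $\kk W$ of the right-angled Coxeter group
\[W=\big\langle g_v:\ g_v^2=1,\ \ g_vg_w=g_wg_v\text{ for }\{v,w\}\in\Delta\big\rangle.\]
The anti-automorphism $\sigma$ of $U$ induced by $g\mapsto g^{-1}$ fixes every $y_v$. It turns a left module $N$ into a right module $N^\sigma$.

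The algebra $\kk[\Delta]$ is Koszul \cite{Fro}. So the two-sided Koszul complex, with terms $U\otimes\kk[\Delta]_i^*\otimes U$, is a free bimodule resolution of $U$ \cite{Pri}. For a left $U$-module $N$ this gives
\begin{equation}\label{eq:koszul}
H^i(\kk[\Delta];\End_\kk N)=\Ext^i_U(N,N),\qquad H^{-i}(\kk[\Delta]^*;N\otimes N)=\Tor_i^U(N^\sigma,N).
\end{equation}

A ring homomorphism $S\to S'$ is a \textbf{homological epimorphism} if multiplication $S'\otimes_SS'\to S'$ is bijective and $\Tor_i^S(S',S')=0$ for $i>0$. Equivalently, the $\Tor$ and $\Ext$ groups of $S'$-modules are the same over $S$ and over $S'$ \cite[Section 4]{GL}. Such maps are closed under composition. They are epimorphisms of rings, so an automorphism or anti-automorphism of $S$ has at most one extension to $S'$.

We construct a homological epimorphism from $U$ to an Artinian ring, one free group at a time.

\begin{lem}\label{lem:series}
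Let $\Gamma$ be the kernel of the natural map $W\to(\Z/2)^V$. There is a chain $1=\Gamma_0\le\Gamma_1\le\dots\le\Gamma_m=\Gamma$ of normal subgroups of $W$ in which each $\Gamma_j/\Gamma_{j-1}$ is free.
\end{lem}

\begin{proof}
Number the vertices $v_1,\dots,v_m$. Let $W_j$ be the subgroup generated by the $g_{v_l}$ with $l>j$. Let $\pi_j:W\to W_j$ be the retraction that kills the other generators, and put $\Gamma_j=\Gamma\cap\ker\pi_j$.

The quotient $\Gamma_j/\Gamma_{j-1}$ is isomorphic to $H=\pi_{j-1}(\Gamma_j)$. This is a normal subgroup of $W_{j-1}$, contained in $\Gamma$ and in $\ker\pi_j$. We have
\[W_{j-1}=W_j*_C(C\times\langle g_{v_j}\rangle),\]
where $C$ is generated by the $g_{v_l}$ with $l>j$ and $v_l$ adjacent to $v_j$. The only nontrivial element of $\ker\pi_j$ in either factor is $g_{v_j}$, and it does not lie in $\Gamma$. So $H$ acts freely on the Bass--Serre tree, and is free.
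\end{proof}

\begin{lem}\label{lem:crossed}
Let $N$ be a normal subgroup of a group $G$, and let $\kk N\to D$ be a homological epimorphism of $\kk$-algebras. Suppose that conjugation by each $g\in G$ extends to an automorphism $\alpha_g$ of $D$. Then $S=D\otimes_{\kk N}\kk G$ is a crossed product $D*(G/N)$, and $\kk G\to S$ is a homological epimorphism. Moreover, an automorphism or anti-automorphism of $G$ that preserves $N$ and extends to $D$ also extends to $S$.
\end{lem}

\begin{proof}
Extensions to $D$ are unique. Hence $\alpha_g\alpha_h=\alpha_{gh}$, and $\alpha_g$ is conjugation by $g$ when $g\in N$. So the rule $(a\otimes g)(b\otimes h)=a\alpha_g(b)\otimes gh$ defines a crossed product. Uniqueness also shows that the extension to $D$ of an (anti-)automorphism of $G$ is compatible with the $\alpha_g$, which gives the last claim.

Since $\kk G$ is free over $\kk N$, we have $\Tor_i^{\kk G}(S,S)=\Tor_i^{\kk N}(D,S)$. As $S$ is a free left $D$-module, this is $S$ for $i=0$ and zero for $i>0$.
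\end{proof}

We need two classical facts about free ideal rings, the rings in which all left and right ideals are free of unique rank. First, a crossed product of a skew field and a free group is a free ideal ring. This follows from Bergman's coproduct theorem; see \cite[Section 1]{HL}. Second, call a square matrix \textbf{full} if it is not a product of two matrices with smaller inner dimension. The universal localization of a free ideal ring at all full matrices is a skew field \cite[Section 7.5]{Coh}.

The next lemma is also known, compare \cite[Chapter 4]{Sch}. We include the short proof.

\begin{lem}\label{lem:fir}
Let $S$ be a $\kk$-algebra that is a free ideal ring, and let $D$ be its universal localization at the full matrices. Then $S\to D$ is a homological epimorphism. Every automorphism or anti-automorphism of $S$ extends to $D$.
\end{lem}

\begin{proof}
Automorphisms and anti-automorphisms preserve fullness, up to transposition, and so they extend. A universal localization is a ring epimorphism. Since $S$ is hereditary, it remains to consider $\Tor_1$.

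An $S$-module is a $D$-module exactly when every full matrix acts bijectively on the appropriate power of it. By the five lemma this condition is closed under extensions. Hence $\Ext^1_S(N,N')=\Ext^1_D(N,N')=0$ for $D$-modules $N$ and $N'$. In particular
\[\Hom_\kk(\Tor_1^S(D,D),\kk)\ =\ \Ext^1_S(D,\Hom_\kk(D,\kk))\ =\ 0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:monomial}]
We construct skew fields $D_j$ and homological epimorphisms $\kk\Gamma_j\to D_j$ such that $\sigma$ and all conjugations by elements of $W$ extend to $D_j$. Start with $D_0=\kk$. Given $D_{j-1}$, Lemma~\ref{lem:crossed} gives a homological epimorphism
\[\kk\Gamma_j\ \longrightarrow\ D_{j-1}*(\Gamma_j/\Gamma_{j-1}),\]
and $\sigma$ and the conjugations extend to the target. By Lemma~\ref{lem:series}, the target is a free ideal ring. Let $D_j$ be its localization from Lemma~\ref{lem:fir}.

Put $D=D_m$. One more application of Lemma~\ref{lem:crossed} gives a homological epimorphism
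\[U=\kk W\ \longrightarrow\ Q:=D*(W/\Gamma)\]
to which $\sigma$ extends. We take $M=Q$, with $U$ acting by left multiplication.

Right multiplications by elements of $D$ commute with $U$, and $M$ has dimension $|W/\Gamma|<\infty$ over $D$. This proves (1). By \eqref{eq:koszul}, the groups in (2) are $\Ext_U^i(Q,Q)=\Ext^i_Q(Q,Q)=0$.

Since $\sigma$ extends to $Q$, both $M$ and $M^*$ are left $Q$-modules, and both $M^\sigma$ and $(M^*)^\sigma$ are right $Q$-modules. So by \eqref{eq:koszul} the groups in (3) are higher $\Tor$ groups over $Q$. They vanish for $M$ because $M$ is free. The module $(M^*)^\sigma$ is $\Hom_\kk(Q,\kk)$ with its natural right action. It is the direct sum of the duals of the finitely many homogeneous components of $Q$, and $W/\Gamma$ permutes these simply transitively. Hence it is isomorphic to $\Hom_\kk(D,\kk)\otimes_DQ$, which is free as well.
\end{proof}

\section{Deformation}\label{sec:deform}

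We now prove Theorem~\ref{thm:exact}. Write $R$ as the quotient of $T$ by a regular sequence of linear forms, where $T$ has a quadratic Gr\"obner basis. Let $T_0$ be the quotient by the initial ideal, and put $\cO=\kk\ps$. The Gr\"obner degeneration \cite[Theorem 15.17]{Eis} is a graded $\cO$-algebra $\cT$ whose graded pieces are free of finite rank, with
\[\cT/\eps\cT=T_0\qquad\text{and}\qquad\cT\otimes_\cO K\cong T\otimes_\kk K=:T_K.\]
Let $M$, $X_0$ and $Q_0$ be as in Proposition~\ref{prop:monomial}.

\begin{lem}\label{lem:lift}
There is an element $X\in\cT_1\otimes_\cO\End_\kk(M)\ps$ that reduces to $X_0$ and satisfies $X^2=0$. The ring $\cQ\subseteq\End_\kk(M)\ps$ of elements commuting with $X$ is $\eps$-adically complete, and it maps onto $Q_0$.
\end{lem}

\begin{proof}
Suppose that $X$ is a lift of $X_0$ with $X^2=\eps^ac$ for some $a\ge1$. From $[X,X^2]=0$ we get $[X,c]=0$. So the reduction of $c$ is a $2$-cocycle in $T_0\otimes\End_\kk M$. By Proposition~\ref{prop:monomial}(2) there is an element $b$ with $c\equiv[X,b]$ modulo $\eps$. Then $(X+\eps^ab)^2$ is divisible by $\eps^{a+1}$. In the limit we obtain $X^2=0$.

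Similarly, suppose that $q$ lifts an element of $Q_0$ and that $[X,q]=\eps^ac$ with $a\ge1$. Then $\eps^a[X,c]=[X^2,q]=0$. So the reduction of $c$ is a $1$-cocycle, hence a coboundary, and we can correct $q$ to the next order. Finally, $\cQ$ is closed in $\End_\kk(M)\ps$, and $\eps q\in\cQ$ implies $q\in\cQ$. So $\cQ$ is complete.
\end{proof}

After inverting $\eps$, the element $X$ is a differential over $T_K$, and hence over its quotients $R_K$ and $A$. We are thus in the setting of Section~\ref{sec:square}. Put $\bQ=\cQ[1/\eps]$.

The Gorenstein property now turns the vanishing on the special fiber into the vanishing that we need on the general fiber.

\begin{lem}\label{lem:vanish}
We have $H^q(A;\bE)=H^q(A;\bE')=0$ for all $q<s$.
\end{lem}

\begin{proof}
Let $N$ be $M$ or $M^*$. Consider the complex $\cT^*\otimes_\cO(N\otimes N)\ps$, where $\cT^*$ is the graded $\cO$-dual. Its terms are $\eps$-adically complete and have no $\eps$-torsion. By Proposition~\ref{prop:monomial}(3), its reduction modulo $\eps$ is exact in negative degrees. So a cocycle of negative degree is a coboundary plus $\eps$ times a cocycle. Iterating this and summing the resulting series, we see that it is a coboundary.

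Inverting $\eps$ gives $H^i(T_K^*;\bE)=H^i(T_K^*;\bE')=0$ for $i<0$. The algebra $A$ is the quotient of $T_K$ by a regular sequence of linear forms, so Lemma~\ref{lem:section} gives the same vanishing for $A^*$. Since $A$ is Gorenstein of socle degree $s$, we have $A^*\cong A(s)$.
\end{proof}

It remains to control the size of $\bM$, and to see that $\bM'$ detects its cohomology.

\begin{lem}\label{lem:length}
The $\bQ$-module $\bM$ has finite length. If $\bN\subseteq\bM^r$ is a $\bQ$-submodule and $u\in\bM^r\setminus\bN$, then there is a $u'\in(\bM')^r$ with $\langle\bN,u'\rangle=0$ and $\langle u,u'\rangle\ne0$.
\end{lem}

\begin{proof}
Let $\overline N\subseteq M^r$ be the set of constant terms of elements of $\bN\cap M^r\ps$. It is a $Q_0$-submodule, by Lemma~\ref{lem:lift}. It is finitely generated, since $M$ has finite length over $Q_0$. Lift generators to $n_1,\dots,n_l\in\bN\cap M^r\ps$, and let $C$ be a $\kk$-linear complement of $\overline N$ in $M^r$.

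Every $x\in M^r\ps$ can be written as $\sum_jq_jn_j+c+\eps x_1$, with $q_j\in\cQ$, $c\in C$ and $x_1\in M^r\ps$. Iterating, and using that $\cQ$ is complete, we get $x\in\sum_j\cQ n_j+C\ps$. Also $\bN\cap C\ls=0$, as one sees from leading coefficients. Hence
\[\bM^r=\bN\oplus C\ls,\]
and the projection to $C\ls$ maps $M^r\ps$ into $C\ps$.

In particular, two nested submodules with the same $\overline N$ have a common complement, and so are equal. Taking $r=1$ gives $\length_\bQ\bM\le\length_{Q_0}M$.

For the second claim, compose the projection with a linear form on $C$, applied to each coefficient, chosen so that the image of $u$ is nonzero. The resulting map $\bM^r\to K$ is $K$-linear and sends $M^r\ps$ into $\cO$. It is therefore determined by its restriction $M^r\to\kk\ps$. This restriction is an element $u'$ of $(M^*)^r\ps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
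Let $i\ne s/2$, and suppose that $u\in A_i\otimes\bM$ is a cocycle but not a coboundary. The coboundaries form a $\bQ$-submodule of $A_i\otimes\bM\cong\bM^{\dim A_i}$. Identify $A_s$ with $K$, so that $A_{s-i}$ is dual to $A_i$. By Lemma~\ref{lem:length} there is a $u'\in A_{s-i}\otimes\bM'$ that pairs to zero with all coboundaries, and with $\langle u,u'\rangle\ne0$. The differentials are adjoint, so the first condition says that $u'$ is a cocycle. This contradicts Proposition~\ref{prop:square}, whose hypothesis holds by Lemma~\ref{lem:vanish}.
\end{proof}

\section{Open questions}\label{sec:open}

The main question left open is whether all $\gamma_c$ are nonnegative for a Gorenstein polytope with a quadratic triangulation. This would be the analogue for polytopes of Gal's conjecture \cite{Gal}. For reflexive polytopes, Theorem~\ref{thm:poly} shows that all derivatives of $\gamma$ are nonnegative at $\frac14$, and the question is whether this point can be moved to $0$. The first undecided coefficient for reflexive polytopes is $\gamma_2$ in dimension six.

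The Gr\"obner basis enters our proof only in the construction of the coefficients. We expect Theorem~\ref{thm:alg} to hold for all Frobenius split Gorenstein Koszul algebras. It would suffice to find a suitable homological epimorphism from the Koszul dual to an Artinian ring.

Characteristic two, on the other hand, is used throughout. The corresponding vanishing statement with coefficients of odd characteristic fails for some right-angled Coxeter groups acting on manifolds \cite{AOS1}. We do not know whether the numerical inequality itself can fail for a Frobenius split Gorenstein Koszul algebra of odd characteristic.

\end{document}
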